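\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Mk}{{\rm M}_k}
\newcommand{\Hh}{{\rm H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Hochschild cohomology of subhomogeneous C$^*$-algebras]{Hochschild cohomology of commutative and subhomogeneous C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bounded Hochschild cohomology groups $\Hh^n(A,A)$ of a separable subhomogeneous C$^*$-algebra vanish for all $n\geq2$. In particular, $\Hh^n(C(X),C(X))=0$ for all $n\geq1$ if $X$ is compact and metrizable. On the other hand, there is a compact Hausdorff space $X$ with $\Hh^n(C(X),C(X))\ne0$ for every $n\geq3$.
\end{abstract}

\maketitle

\section{Introduction and the main results}

Let $A$ be a C$^*$-algebra and $E$ a Banach $A$-bimodule. An {\em $n$-cochain} is a bounded $n$-linear map $\phi:A^n\to E$, and its {\em coboundary} is
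\begin{equation}\label{cob}
\begin{split}
\partial\phi(a_0,\ldots,a_n)={}&a_0\phi(a_1,\ldots,a_n)+\sum_{l=1}^n(-1)^l\phi(a_0,\ldots,a_{l-1}a_l,\ldots,a_n)\\
&+(-1)^{n+1}\phi(a_0,\ldots,a_{n-1})a_n.
\end{split}
\end{equation}
If $\partial\phi=0$, then $\phi$ is a {\em cocycle}. If $\phi=\partial\psi$, then $\psi$ is a {\em primitive} of $\phi$. The Hochschild cohomology group $\Hh^n(A,E)$ is the space of $n$-cocycles modulo those which have a primitive. The algebra $A$ is {\em subhomogeneous} if the dimensions of its irreducible representations are bounded by a finite constant. We shall decide whether the groups $\Hh^n(A,A)$ of a commutative C$^*$-algebra have to vanish. The answer depends on separability.

\begin{theorem}\label{th1}
If $A$ is a separable subhomogeneous C$^*$-algebra, then $\Hh^n(A,A)=0$ for all $n\geq2$. In particular, $\Hh^n(C(X),C(X))=0$ for every compact metrizable space $X$ and all $n\geq1$.
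\end{theorem}

\begin{theorem}\label{th2}
There is a compact Hausdorff space $X$ such that $\Hh^n(C(X),C(X))\ne0$ for every $n\geq3$. For $n=3$ there is such a space of weight $\aleph_1$.
\end{theorem}

Kamowitz \cite{Ka} proved in 1962 that $\Hh^n(C(X),C(X))=0$ for $n=1,2$ and every compact Hausdorff space $X$. Johnson \cite{J} extended this to commutative amenable Banach algebras and symmetric bimodules. Whether the vanishing continues in higher degrees is an old question (see \cite{J}, \cite{He} and \cite{SS} for the subject and its problems). To our knowledge it has been open even for $n=3$ and $X=[0,1]$. The answer is positive when $C(X)$ is a von Neumann algebra, by the work of Kadison and Ringrose \cite{KR}, and a proof of their conjecture that $\Hh^n(N,N)=0$ for all von Neumann algebras $N$ is given in the recent preprint \cite{O}. For a C$^*$-algebra $A$, however, such results provide only a primitive with values in $A^{**}$, and the problem is to find one with values in $A$.

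Degree one has to be excluded in the first assertion of Theorem \ref{th1}. For example, on the algebra of convergent sequences of $2\times2$ matrices with a diagonal limit, the commutator with the sequence $((-1)^je_{11})_j$ is an outer derivation. The separable C$^*$-algebras without outer derivations were determined by Elliott \cite{El} and by Akemann and Pedersen \cite{AP}.

One step in our proof of Theorem \ref{th1} resembles a construction in Magajna's paper \cite{M}. There, maps which are not uniform limits of elementary operators are obtained as sums $x\mapsto\sum_ie_ixf_i$, where $(e_i)$ and $(f_i)$ are orthogonal sequences of positive contractions. Orthogonality keeps the partial sums bounded. Separability makes it possible to choose the coefficients so that the series converges in norm at each $x$, although not uniformly, and then the sum takes its values in $A$ and not merely in $A^{**}$. We use a series of this kind, with a cocycle in place of the product.

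For commutative algebras the series can be written down at once. Fix continuous functions $\eta_i:[0,1]\to[0,1]$ ($i=0,1,\ldots$) such that
\begin{equation}\label{eta}
\eta_i=0\ \text{ outside }\ (2^{-i-1},2^{-i+1}),\qquad\sum_i\eta_i^2=1\ \text{ on }\ (0,1].
\end{equation}
At most two of them are nonzero at any point. Let $X$ be a compact metric space of diameter at most $1$, and put $e_i^x=\eta_i({\rm dist}(x,\cdot))\in C(X)$. If $\phi$ is an $n$-cocycle ($n\geq2$) which vanishes whenever one of its arguments is constant, then a primitive of $\phi$ is given by
\begin{equation}\label{comm}
\psi(f_1,\ldots,f_{n-1})(x)=-\sum_{i=0}^{\infty}\phi\big(e_i^x,\,e_i^x(f_1-f_1(x)),\,f_2,\ldots,f_{n-1}\big)(x).
\end{equation}
The series is controlled by the identity
\begin{equation}\label{signs}
\sum_{i\in I}t(u_i,v_i)=2^{-|I|}\sum_{\epsilon\in\{-1,1\}^I}t\Big(\sum_{i\in I}\epsilon_iu_i,\sum_{i\in I}\epsilon_iv_i\Big),
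\end{equation}
valid for every bilinear map $t$ and finite set $I$. It shows that the tails in (\ref{comm}) are dominated by the modulus of continuity of $f_1$, so the sum is a continuous function of $x$. For a single point $x$, the tensor $\sum_ie_i^x\otimes e_i^xf$ is the one used by Helemskii to prove projectivity of ideals of $C(X)$ (see \cite{He}). What matters here is that it depends continuously on $x$. In Section 2 we carry out the construction in full, with finite dimensional representations in place of points.

Theorem \ref{th2} says that in the nonmetrizable case nothing can replace (\ref{comm}). The first step of its proof is a translation into a selection problem, like the one used for extensions of operators into $C(X)$ (see \cite{Z}), and we take this step here.

By a {\em scalar cochain} on an algebra we mean a cochain with values in $\C$, on which the algebra acts by zero. For such cochains the first and the last term in (\ref{cob}) disappear. Let $\kappa$ be an uncountable regular cardinal, let $K=[0,\kappa]$ have the order topology, and put
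$$M=\{f\in C(K):\ f(\kappa)=0\}.$$
Let $Y_n$ be the set of scalar $n$-cocycles on $M$ of norm at most $1$. It is compact in the topology of pointwise convergence. A {\em selection} on $Y_n$ is a map $\sigma$ which assigns to each $y\in Y_n$ a primitive $\sigma(y)$ of $y$, so that $\sup_y\|\sigma(y)\|<\infty$ and all the functions $y\mapsto\sigma(y)(f_1,\ldots,f_{n-1})$ are continuous.

\begin{lemma}\label{sel}
Let $n\geq2$ and $X=K\times Y_n\times Z$, where $Z$ is a nonempty compact Hausdorff space. If $\Hh^n(C(X),C(X))=0$, then there is a selection on $Y_n$.
\end{lemma}

\begin{proof}
For $F\in C(X)$ and $x=(t,y,z)\in X$ define $F_x\in M$ by
$$F_x(s)=F(\min(s,t),y,z)-F(x)\quad(s\in K).$$
This expression is jointly continuous on the compact space $K\times X$, so $x\mapsto F_x$ is norm continuous. Hence
$$\Phi(F^1,\ldots,F^n)(x)=y(F^1_x,\ldots,F^n_x)$$
defines a cochain on $C(X)$ with values in $C(X)$. We have
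$$(FG)_x=F_xG_x+F(x)G_x+G(x)F_x.$$
When this is substituted into (\ref{cob}), the terms containing a factor $F^j(x)$ cancel in pairs, and we are left with $\partial\Phi(F^0,\ldots,F^n)(x)=\partial y(F^0_x,\ldots,F^n_x)=0$. By hypothesis, $\Phi=\partial\Psi$ for some cochain $\Psi$.

Regard each $f\in M$ as a function on $X$ depending only on the first coordinate. Fix $z\in Z$ and put
$$\sigma(y)(f_1,\ldots,f_{n-1})=\Psi(f_1,\ldots,f_{n-1})(\kappa,y,z).$$
For $x=(\kappa,y,z)$ and $f\in M$ we have $f(x)=0$ and $f_x=f$. Therefore $\partial\sigma(y)=y$. Moreover, $\|\sigma(y)\|\leq\|\Psi\|$, and the required continuity is clear.
\end{proof}

It remains to show that there is no selection if $n\geq3$ and $\kappa$ is large. In Section 3 we find cocycles of norm at most $1$ on $\C^N$ for which a certain vanishing condition forces the primitive to have a large norm. In Section 4 we show, by a partition argument, that a selection would produce primitives of bounded norm which satisfy this condition. The large norms come from the unboundedness of triangular truncation \cite{KP}, which also underlies Helemskii's estimates of global dimension \cite{He}. Large ordinals were used by Moran \cite{Mo} to obtain algebras $C(X)$ of infinite global dimension, which is a statement about arbitrary coefficient modules.

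We write $\Mk$ for the $k\times k$ complex matrices, $e_{pq}$ for their matrix units and $\hat\otimes$ for the projective tensor product. The algebra obtained by adjoining a new unit to $A$ (even if $A$ has one) is denoted by $A^1$.

\section{A reduction to matrix valued functions}

Let $A$ be a separable C$^*$-algebra, $\Omega$ a compact Hausdorff space, $C=C(\Omega,\Mk)$ and $\pi:A^1\to C$ a unital $*$-homomorphism. Consider the Banach spaces
$$F_1=C(\Omega,\Mk\otimes A^1),\qquad F_2=C(\Omega,\Mk\otimes(A^1\hat\otimes A^1)).$$
The tensors $c\otimes a$ and $c\otimes a\otimes b$ ($c\in C$, $a,b\in A^1$) span dense subspaces of $F_1$ and $F_2$. On both spaces $C$ acts on the left through the first factor, and $A^1$ acts on the right through the last factor. We make $F_1$ into the C$^*$-algebra $C(\Omega,\Mk^{\rm op}\otimes A^1)$, whose product is
$$(c\otimes a)\cdot(c'\otimes b)=c'c\otimes ab.$$
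Thus $z\cdot(c\otimes b)=czb$ for $z\in F_1$. Define
\begin{align*}
&\mu:F_1\to C,&&\mu(c\otimes a)=c\pi(a),\\
&d:F_2\to F_1,&&d(c\otimes a\otimes b)=c\pi(a)\otimes b-c\otimes ab,\\
&t:F_1\times F_1\to F_2,&&t(c\otimes a,c'\otimes b)=c'c\otimes a\otimes b,\\
&D:A^1\to F_1,&&D(a)=\pi(a)\otimes1-1\otimes a.
\end{align*}
The first three maps act separately at each point of $\Omega$, by finite sums over matrix entries, so they extend to bounded linear or bilinear maps on the indicated spaces. Since $\mu(czb)=c\mu(z)\pi(b)$, the kernel of $\mu$ is a closed right ideal of $F_1$. It contains the range of $D$. A calculation on elementary tensors gives
\begin{equation}\label{t}
t(x,czb)=c\,t(x,z)\,b,\qquad d\,t(x,z)=-x\cdot z\quad(x\in\ker\mu,\ z\in F_1),
\end{equation}
and also $D(ab)=\pi(a)D(b)+D(a)b$.

\begin{lemma}\label{rho}
There is a bounded linear map $\rho:A^1\to F_2$ such that
$$d\rho(a)=D(a)\quad\text{and}\quad\rho(ab)=\pi(a)\rho(b)+\rho(a)b\quad(a,b\in A^1).$$
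\end{lemma}

\begin{proof}
Let $(a_j)_{j\geq1}$ be dense in the unit ball of $A^1$, and put
$$h=\sum_{j=1}^{\infty}2^{-j-2}D(a_j)\cdot D(a_j)^*.$$
Then $h$ is a positive contraction in $\ker\mu$. Let $W$ be the closure of $h\cdot F_1$, a closed right ideal of $F_1$. From $D(a_j)\cdot D(a_j)^*\leq2^{j+2}h$ we get $D(a_j)\in W$, hence $D(A^1)\subseteq W$.

With the functions (\ref{eta}), put $e_i=\eta_i(h)\in\ker\mu$. We claim that
\begin{equation}\label{series}
\lambda(z)=-\sum_{i=0}^{\infty}t(e_i,e_i\cdot z)
\end{equation}
converges in norm for each $z\in W$. Every finite sum $\sum\pm e_i$ has norm at most $2$. By (\ref{signs}), the partial sums of (\ref{series}) therefore have norm at most $4\|t\|\|z\|$. If $z=h\cdot w$, then $\|e_i\cdot z\|\leq2^{-i+1}\|w\|$ and the series converges absolutely. Such elements are dense in $W$, so the claim follows, and $\lambda:W\to F_2$ is bounded.

By (\ref{t}) we have $\lambda(czb)=c\lambda(z)b$ and
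$$d\lambda(z)=\sum_ie_i^2\cdot z=z\quad(z\in W).$$
Thus $\rho=\lambda D$ has the required properties.
\end{proof}

\begin{lemma}\label{van}
Let $U\subseteq\Omega$ be open and let $E=\{f\in C:\ f=0\text{ outside }U\}$, regarded as an $A$-bimodule through $\pi$. Then $\Hh^n(A,E)=0$ for all $n\geq2$.
\end{lemma}

\begin{proof}
Let $\phi$ be an $n$-cocycle. Extend it to $A^1$ so that it vanishes whenever one of its arguments is $1$. The extension is still a cocycle: if some $a_j$ in (\ref{cob}) is $1$, two terms cancel and the others vanish.

For a bounded linear map $T:A^1\hat\otimes A^1\to E$ and $z=[z_{pq}]\in F_2$, put
$$\tilde T(z)(\omega)=\sum_{p,q}e_{pq}\,T(z_{pq}(\omega))(\omega)\quad(\omega\in\Omega).$$
The supremum norm of $\tilde T(z)$ is at most a constant multiple of $\|T\|\|z\|$, and $\tilde T(c\otimes a\otimes b)=cT(a\otimes b)\in E$. By density, $\tilde T$ is a bounded left $C$-module map from $F_2$ into $E$. Taking $T(a\otimes b)=\phi(a,b,a_3,\ldots,a_n)$, we write $\phi(z,a_3,\ldots,a_n)$ for $\tilde T(z)$. In the same way we define $\phi(z,a_2,\ldots,a_n)$ for $z\in F_1$.

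Multiply the identity $\partial\phi(a,b,a_2,\ldots,a_n)=0$ on the left by $c\in C$. For $z=c\otimes a\otimes b$, and hence for all $z\in F_2$, this gives
\begin{equation}\label{id}
\begin{split}
\phi(dz,a_2,\ldots,a_n)={}&-\phi(za_2,a_3,\ldots,a_n)-\sum_{l=3}^n(-1)^l\phi(z,a_2,\ldots,a_{l-1}a_l,\ldots,a_n)\\
&+(-1)^n\phi(z,a_2,\ldots,a_{n-1})a_n.
\end{split}
\end{equation}
Define a cochain with values in $E$ by
$$\psi(a_1,\ldots,a_{n-1})=\phi(\rho(a_1),a_2,\ldots,a_{n-1}).$$
By Lemma \ref{rho}, the first two terms of $\partial\psi(a_1,\ldots,a_n)$ add up to
$$\phi\big(\pi(a_1)\rho(a_2)-\rho(a_1a_2),a_3,\ldots,a_n\big)=-\phi(\rho(a_1)a_2,a_3,\ldots,a_n).$$
The remaining terms are the remaining terms on the right side of (\ref{id}) with $z=\rho(a_1)$. Consequently
$$\partial\psi(a_1,\ldots,a_n)=\phi(D(a_1),a_2,\ldots,a_n)=a_1\phi(1,a_2,\ldots,a_n)-\phi(a_1,\ldots,a_n).$$
The first term on the right is zero, so the restriction of $-\psi$ to $A$ is a primitive of $\phi$.
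\end{proof}

For $k\geq1$ let $J_k$ be the intersection of the kernels of all $*$-homomorphisms $A\to\Mk$, degenerate ones included, and let $J_0=A$. These ideals decrease with $k$. The description of their quotients in the next proof goes back to Fell \cite{F}.

\begin{lemma}\label{layer}
If $A$ is separable, then $\Hh^n(A,J_{k-1}/J_k)=0$ for all $k\geq1$ and $n\geq2$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the compact space of all $*$-homomorphisms $\omega:A\to\Mk$, with the topology of pointwise convergence. Define $\pi:A^1\to C(\Omega,\Mk)$ by $\pi(a)(\omega)=\omega(a)$ ($a\in A$) and $\pi(1)=1$. The set
$$U=\{\omega\in\Omega:\ \omega(J_{k-1})\ne0\}$$
is open and invariant under conjugation by unitary matrices. Let $E$ be as in Lemma \ref{van}, and let $B$ be the C$^*$-subalgebra of all $f\in E$ such that $f(u\omega u^*)=uf(\omega)u^*$ for all $\omega$ and all unitary $u$. Then $\pi$ maps $J_{k-1}$ into $B$, with kernel $J_k$.

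We show that $\pi(J_{k-1})=B$. A reducible representation on $\C^k$ annihilates $J_{k-1}$. Hence each $\omega\in U$ is irreducible, and $\omega(J_{k-1})=\Mk$. Every irreducible representation of $B$ is contained in the restriction of an irreducible representation of $E$ \cite[2.10.2]{Di}. It is therefore equivalent to the evaluation at some $\omega\in U$, and it remains irreducible on $\pi(J_{k-1})$. Suppose that $\omega,\omega'\in U$ satisfy $\omega'=u\omega u^*$ on $J_{k-1}$. Choosing $e\in J_{k-1}$ with $\omega(e)=1$, we get $\omega'(a)=\omega'(ae)=u\omega(a)u^*$ for all $a\in A$, so the two evaluations are equivalent on $B$. Now a C$^*$-subalgebra of a liminal C$^*$-algebra is the whole algebra if irreducible representations remain irreducible on it and inequivalent ones remain inequivalent \cite[11.1]{Di}. Thus $\pi$ induces an isomorphism of $A$-bimodules $J_{k-1}/J_k\to B$.

Finally, averaging over the unitary group,
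$$(Pf)(\omega)=\int u^*f(u\omega u^*)u\,du,$$
defines a contractive $A$-bimodule projection of $E$ onto $B$. A cocycle with values in $B$ has a primitive $\psi$ with values in $E$ by Lemma \ref{van}, and $P\psi$ is a primitive with values in $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\phi$ be an $n$-cocycle ($n\geq2$) with values in $J_{k-1}$. By Lemma \ref{layer}, its image in $J_{k-1}/J_k$ has a primitive. The quotient map onto a separable nuclear C$^*$-algebra has a contractive linear right inverse \cite{CE}, and $J_{k-1}/J_k$ is such an algebra. So the primitive lifts to a cochain $\psi$ with values in $J_{k-1}$, and $\phi-\partial\psi$ is a cocycle with values in $J_k$. Since $J_0=A$ and $J_k=0$ for large $k$, finitely many such steps produce a primitive of any cocycle with values in $A$. The case $n=1$ of the last assertion is the classical fact that $C(X)$ has no nonzero derivations.
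\end{proof}

\section{The cochains of a finite dimensional commutative C$^*$-algebra}

In this section all cochains are scalar and $r\geq1$ is fixed. The C$^*$-algebra $R=\C^N$ has the basis
$$q_i=(1,\ldots,1,0,\ldots,0)\quad(\text{$i$ ones},\ i=1,\ldots,N),$$
and $q_iq_j=q_{\min(i,j)}$. For a nonempty set $S\subseteq\{1,\ldots,N\}$, the span $R_S$ of $\{q_i:i\in S\}$ is a subalgebra with unit $q_{\max S}$. We call an $(r+1)$-cochain {\em reduced} if it vanishes at $(q_{i_0},\ldots,q_{i_r})$ whenever two of the indices coincide. Equivalently, it vanishes on $R_S$ whenever $|S|\leq r$.

The first lemma is proved by the method of acyclic models. A homotopy of this kind for general semilattice algebras was constructed by Choi \cite{Ch}.

\begin{lemma}\label{rigid}
A reduced $(r+1)$-cocycle on $R$ is zero.
\end{lemma}

\begin{proof}
Identify cochains with linear functionals on the tensor powers of $R$. Then $\partial\zeta=\zeta\circ\delta$, where $\delta=0$ on $R$ and
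$$\delta(x_0\otimes\cdots\otimes x_m)=\sum_{l=1}^m(-1)^lx_0\otimes\cdots\otimes x_{l-1}x_l\otimes\cdots\otimes x_m.$$
If $w\in R_S^{\otimes m}$ and $\delta w=0$, then $w=\delta(-q_{\max S}\otimes w)$.

We construct linear maps $s:R^{\otimes m}\to R^{\otimes(m+1)}$ ($m\geq1$) such that
$$\delta s+s\delta={\rm id}\quad\text{and}\quad s(R_S^{\otimes m})\subseteq R_S^{\otimes(m+1)}\ \text{ for all }S.$$
For $m=1$ put $s(q_i)=-q_i\otimes q_i$. For $m\geq2$ let $z=q_{i_1}\otimes\cdots\otimes q_{i_m}$ and $S=\{i_1,\ldots,i_m\}$. By the inductive hypothesis, $w=z-s\delta z$ lies in $R_S^{\otimes m}$ and $\delta w=0$. So we may put $s(z)=-q_{\max S}\otimes w$.

Let $\zeta$ be a reduced $(r+1)$-cocycle. Each basis tensor of length $r$ involves at most $r$ indices, hence $\zeta\circ s=0$ on $R^{\otimes r}$. Therefore $\zeta=\zeta\circ\delta\circ s+\zeta\circ s\circ\delta=0$.
\end{proof}

\begin{lemma}\label{hilb}
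For each $L$ there are a bilinear form $b$ and a linear functional $\nu$ on $\C^L$ such that
$$\nu(q_i)=b(q_i,q_i)\quad(i=1,\ldots,L),\qquad\|b\|\leq4,\qquad\|\nu\|\geq\log L-1.$$
\end{lemma}

\begin{proof}
Put
$$b(x,y)=\frac1L\sum_{i\ne j}\frac{(-1)^jx_iy_j}{i-j}.$$
By Hilbert's inequality, the matrix with entries $1/(i-j)$ off the diagonal and zeros on the diagonal has norm less than $4$ on $\ell^2$. Hence $\|b\|\leq4$ for the supremum norm of $\C^L$.

Define $\nu$ by $\nu(q_i)=b(q_i,q_i)$. With $q_0=0$, its value at the $i$-th coordinate vector is
$$b(q_i,q_i)-b(q_{i-1},q_{i-1})=\frac1L\sum_{j<i}\frac{(-1)^j-(-1)^i}{i-j}=-\frac{2(-1)^i}{L}\sum_{l<i,\ l\ {\rm odd}}\frac1l.$$
The modulus of this number is at least $(\log i)/L$. Thus $\|\nu\|\geq(\log L!)/L\geq\log L-1$.
\end{proof}

\begin{lemma}\label{big}
For each $c>0$ there are $N\geq r$ and a reduced $(r+1)$-cochain $\psi$ on $\C^N$ such that $\|\partial\psi\|\leq1$ and $\|\psi\|>c$.
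\end{lemma}

\begin{proof}
Take $L$ large, $b$ and $\nu$ as in Lemma \ref{hilb}, and $N=r(L+1)$. For $j=1,\ldots,r$ put $u_j=(j-1)(L+1)$ and $I_j=\{u_j+1,\ldots,u_j+L\}$, and define $\Delta_j:\C^N\to\C^L$ by
$$\Delta_j(x)=(x_{u_j+i}-x_{u_j+L+1})_{i=1}^L.$$
Then $\Delta_jq_i=q_{i-u_j}$ if $i\in I_j$, and $\Delta_jq_i=0$ otherwise. Put
$$\nu_j(x)=\nu(\Delta_jx),\qquad b_j(x,y)=b(\Delta_jx,\Delta_jy).$$
These forms vanish on basis vectors with indices outside $I_j$, and they satisfy
$$b_j(q_i,q_i)=\nu_j(q_i),\qquad\nu_j(1)=0,\qquad\|\nu\|\leq\|\nu_j\|\leq2\|\nu\|,\qquad\|b_j\|\leq16.$$
Consider the $r$-cochain $\chi(x_1,\ldots,x_r)=\nu_1(x_1)\cdots\nu_r(x_r)$. Since $\nu_1(1)=0$, we have $\partial\chi(1,x_1,\ldots,x_r)=-\chi(x_1,\ldots,x_r)$, so
\begin{equation}\label{chi}
\|\partial\chi\|\geq\|\chi\|\geq\|\nu\|^r.
\end{equation}
We shall make $\partial\chi$ reduced by subtracting a cochain of much smaller norm.

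Let $\tau:\{0,\ldots,r\}\to\{1,\ldots,r\}$ be a surjection. It takes exactly one value $j$ twice, say at $l<l'$. Put
$$b_\tau(x_0,\ldots,x_r)=b_j(x_l,x_{l'})\prod_{m\ne l,l'}\nu_{\tau(m)}(x_m).$$
Let $c_\tau$ be the sum of the signs $(-1)^m$ over those $m\in\{1,\ldots,r\}$ for which
$$\big(\tau(0),\ldots,\min(\tau(m-1),\tau(m)),\ldots,\tau(r)\big)=(1,\ldots,r).$$
The numbers $c_\tau$ do not depend on $L$. Hence $\theta=\sum_\tau c_\tau b_\tau$ satisfies
\begin{equation}\label{theta}
\|\theta\|\leq c_0\|\nu\|^{r-1},
\end{equation}
where $c_0>0$ depends only on $r$.

To see that $\partial\chi-\theta$ is reduced, consider a tuple $(q_{i_0},\ldots,q_{i_r})$ with at most $r$ distinct indices. If none of the indices lies in some $I_j$, then $\partial\chi$ and all the $b_\tau$ vanish at this tuple. Otherwise the indices are $s_1<\cdots<s_r$ with $s_j\in I_j$, and $i_m=s_{\tau(m)}$ for a unique surjection $\tau$. At such a tuple
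$$\partial\chi=c_\tau\prod_{j=1}^r\nu_j(q_{s_j}),\qquad b_\tau=\prod_{j=1}^r\nu_j(q_{s_j}),\qquad b_{\tau'}=0\quad(\tau'\ne\tau).$$
So $\partial\chi$ and $\theta$ agree in both cases.

Now put
$$\psi=\frac{\partial\chi-\theta}{(r+1)c_0\|\nu\|^{r-1}}.$$
Since $\partial\partial\chi=0$ and $\|\partial\theta\|\leq(r+1)\|\theta\|$, we get $\|\partial\psi\|\leq1$ from (\ref{theta}). By (\ref{chi}) and (\ref{theta}),
$$\|\psi\|\geq\frac{\|\nu\|-c_0}{(r+1)c_0},$$
which exceeds $c$ if $L$ is large enough.
\end{proof}

\section{A reduction to finite dimensional algebras}

Recall that $\beth_0=\aleph_0$, $\beth_{m+1}=2^{\beth_m}$ and $\beth_\omega=\sup_m\beth_m$. We shall use the Erd\H os--Rado theorem \cite[Chapter 9]{Je}: if the $r$-element subsets of a set of cardinality greater than $\beth_{r-1}$ are coloured with countably many colours, then there is an infinite subset all of whose $r$-element subsets have the same colour.

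\begin{lemma}\label{free}
Let $r\geq1$ and let $\kappa>\beth_{r-1}$ be a regular cardinal. Suppose that a finite set $T(S)\subseteq[0,\kappa)$ is given for each $r$-element set $S\subseteq[0,\kappa)$. Then there is an infinite set $\Gamma\subseteq[0,\kappa)$ with the following property. If $S\subseteq\Gamma$ has $r$ elements and $\gamma<\gamma'$ are in $\Gamma\cup\{\kappa\}$, then
$$S\cap[\gamma,\gamma']=\emptyset\quad\text{implies}\quad T(S)\cap[\gamma,\gamma')=\emptyset.$$
\end{lemma}

\begin{proof}
Since $\kappa$ is regular and uncountable, we can choose recursively an increasing sequence of length $\kappa$ in $[0,\kappa)$, each term of which exceeds all the elements of $T(S)$ for every $r$-element set $S$ of earlier terms. For any subset $\Gamma$ of this sequence, the implication holds when $\gamma'=\kappa$.

Colour the $r$-element subsets $S$ of the sequence by the numbers $|T(S)|$. The Erd\H os--Rado theorem gives an infinite subset on which $|T(S)|$ has a constant value $p$. Next colour each subset $F=\{\gamma_1<\cdots<\gamma_{r+2}\}$ of this infinite set by
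$$\big\{j\in\{1,\ldots,r+1\}:\ T(F\setminus\{\gamma_j,\gamma_{j+1}\})\cap[\gamma_j,\gamma_{j+1})\ne\emptyset\big\}.$$
By Ramsey's theorem there is an infinite set $\Gamma$ on which this colour is constant. It suffices to show that the constant colour is the empty set.

Suppose that it contains $j$. Choose $p+2$ consecutive elements of $\Gamma$, and a set $S\subseteq\Gamma$ consisting of $j-1$ elements below them and $r+1-j$ elements above them. The $p+2$ elements determine $p+1$ disjoint intervals, each of which meets $T(S)$. This contradicts $|T(S)|=p$.
\end{proof}

We return to $K$, $M$ and $Y_n$ as defined before Lemma \ref{sel}.

\begin{lemma}\label{nosel}
If $n\geq3$ and $\kappa>\beth_{n-3}$ is regular, there is no selection on $Y_n$.
\end{lemma}

\begin{proof}
Put $r=n-2$ and suppose that $\sigma$ is a selection. Subtracting the cocycle $\sigma(0)$, we may assume that $\sigma(0)=0$. Let $c>0$ be a bound for the norms $\|\sigma(y)\|$. Choose $N$ and $\psi$ for this $c$ by Lemma \ref{big}, and put $\phi=\partial\psi$. Since $\psi$ is reduced and each $R_S$ is a subalgebra, $\phi$ vanishes on $R_S$ whenever $|S|\leq r$. We shall find a reduced primitive of $\phi$ of norm at most $c$.

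For $\alpha=(\alpha_1,\ldots,\alpha_N)\in K^N$ define a contractive homomorphism
$$v_\alpha:M\to\C^N,\qquad v_\alpha(f)=(f(\alpha_1),\ldots,f(\alpha_N)),$$
and put
$$y_\alpha(f_1,\ldots,f_n)=\phi(v_\alpha(f_1),\ldots,v_\alpha(f_n)).$$
Then $\alpha\mapsto y_\alpha$ is a continuous map from $K^N$ into $Y_n$. For $\gamma<\kappa$ let $p_\gamma\in M$ be the characteristic function of $[0,\gamma]$.

Fix $\varepsilon>0$ and an $r$-element set $S\subseteq[0,\kappa)$. The finitely many functions
\begin{equation}\label{g}
g(\alpha)=\sigma(y_\alpha)(p_{\gamma_0},\ldots,p_{\gamma_r})\qquad(\gamma_0,\ldots,\gamma_r\in S)
\end{equation}
are continuous on $K^N$. By the Stone--Weierstrass theorem, each is within $\varepsilon/2$ of a polynomial in finitely many of the functions $\alpha\mapsto p_\gamma(\alpha_i)$. Hence there is a finite set $T(S)\subseteq[0,\kappa)$ such that all the functions (\ref{g}) satisfy
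\begin{equation}\label{osc}
|g(\alpha)-g(\alpha')|\leq\varepsilon\quad\text{if }\ \alpha_i\leq\alpha_i'\ \text{ and }\ T(S)\cap[\alpha_i,\alpha_i')=\emptyset\ \text{ for all }i.
\end{equation}
Apply Lemma \ref{free} to the sets $T(S)$, and choose in $\Gamma$ elements
$$\alpha_1<\beta_1<\alpha_2<\beta_2<\cdots<\alpha_N<\beta_N.$$
The linear map $\iota:\C^N\to M$ with $\iota(q_i)=p_{\beta_i}$ is an isometric homomorphism, and $v_\alpha\iota$ is the identity. Therefore
$$\psi_\varepsilon(x_0,\ldots,x_r)=\sigma(y_\alpha)(\iota(x_0),\ldots,\iota(x_r))$$
is a primitive of $\phi$ with $\|\psi_\varepsilon\|\leq c$.

We claim that $|\psi_\varepsilon(q_{i_0},\ldots,q_{i_r})|\leq\varepsilon$ whenever two of the indices coincide. Choose an $r$-element set $I\subseteq\{1,\ldots,N\}$ containing all the indices, and let $S=\{\beta_i:i\in I\}$. Define $\alpha'\in K^N$ as follows. If $i\leq\max I$, put $\alpha_i'=\alpha_j$, where $j$ is the least element of $I$ with $j\geq i$. If $i>\max I$, put $\alpha_i'=\kappa$. No interval $[\alpha_i,\alpha_i']$ meets $S$. By Lemma \ref{free}, no interval $[\alpha_i,\alpha_i')$ meets $T(S)$, so (\ref{osc}) applies. On the other hand, $v_{\alpha'}$ maps $M$ into $R_I$, where $\phi$ vanishes. Hence $y_{\alpha'}=0$ and $\sigma(y_{\alpha'})=0$, so that $g(\alpha')=0$ for all the functions (\ref{g}). This proves the claim.

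The cochains on $\C^N$ of a given degree form a finite dimensional space. So the $\psi_\varepsilon$ have a cluster point $\psi_0$ as $\varepsilon\to0$, and $\psi_0$ is a reduced primitive of $\phi$ with $\|\psi_0\|\leq c$. Then $\psi-\psi_0$ is a reduced cocycle, so $\psi=\psi_0$ by Lemma \ref{rigid}. This contradicts $\|\psi\|>c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\kappa$ be the successor cardinal of $\beth_\omega$ and let
$$X=K\times\prod_{n\geq3}Y_n.$$
By Lemmas \ref{sel} and \ref{nosel}, $\Hh^n(C(X),C(X))\ne0$ for every $n\geq3$.

For $n=3$ the same lemmas apply with $\kappa=\aleph_1$ and $X=K\times Y_3$. In this case $M$ has a dense subset of cardinality $\aleph_1$, so $Y_3$ has weight at most $\aleph_1$, and $X$ has weight $\aleph_1$.
\end{proof}

By Theorem \ref{th1}, the weight $\aleph_1$ is the least possible in degree three. We do not know whether it suffices in higher degrees. Nor do we know whether, for metrizable $X$ and $n\geq3$, the group $\Hh^n(C(X),E)$ vanishes for every symmetric Banach bimodule $E$.

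\end{document}
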